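# One Seat Is Enough: Optimal Capacity Modification for Stable Matching with Couples

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hospitals/residents market with couples may have no stable matching. Nguyen and Vohra (2018) proved that one always exists after changing each capacity by at most two, and left open whether one seat is enough. We prove that it is, for arbitrary preferences, with total capacity unchanged or increased by one. More generally, if doctors apply in families of at most ℓ members, it suffices to change each capacity by at most ℓ−1 and to raise the total by at most ℓ−1. Both bounds are optimal for every ℓ. If capacities may only increase, the optimal bound per hospital is 2ℓ−2. For couples this answers a question of Wu, Xu and Biró. The proof does not round a fractional matching. It applies a Sperner-type lemma directly to integer admission cutoffs.

## 1. Introduction

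Capacity modification asks how little the capacities of a matching market must change so that a desirable stable matching exists. Chen and Csáji [3] study this question for school choice, measuring both the largest and the total change. In that setting a stable matching always exists [9], and the changes secure additional properties. When couples apply jointly, as they do in residency matching, stability itself can fail [18]. We determine exactly how much change is needed to restore it in the worst case.

### 1.1 Previous results

Nguyen and Vohra [16] proved that every market with couples has a stable matching after changing each capacity by at most 2, with total change between 0 and 4. They obtain a fractional solution from Scarf's lemma and round it.

Wu, Xu and Biró [20] improved the total change to 0 or 1, for couples whose members must be both matched or both unmatched. They also showed that total change 0 cannot be guaranteed. Their bound per hospital is still 2.

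The bound 1 per hospital was known only for restricted preferences: for couples who apply to the same hospital [7], and for sub-responsive, sub-complete couples [6]. In the latter class, increases by at most one suffice [20].

For general preferences, two questions are listed as open in [20, Table 1]. The first goes back to [16].

1. Does changing each capacity by at most one always suffice?
2. Does *increasing* each capacity by at most one always suffice?

We show that the answers are yes and no, respectively.

### 1.2 Model

There are hospitals $H=\{1,\dots,n\}$ with integer capacities $q_h\ge0$. The doctors are partitioned into **families** of size at most $\ell$. The case $\ell=2$ is the usual model with singles and couples.

An **option** of a family $f$ is a map $o:f\to H\cup\{0\}$, where $0$ means unmatched. An option may send several members to the same hospital, and it may leave some members unmatched. Each family has an arbitrary strictly ordered list of options. The list ends with the **null option**, which leaves all members unmatched. Each hospital strictly ranks its applicants.

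A **matching** $\mu$ gives every family $f$ an option $\mu(f)$ from its list, so that the set $\mu(h)$ of doctors at $h$ has size at most $q_h$. The hospital is **full** if equality holds.

A family $f$ **blocks** with an option $o\succ_f\mu(f)$ if, for every hospital $h$, all doctors in $o^{-1}(h)$ are among the $q_h$ best doctors of $\mu(h)\cup o^{-1}(h)$. A matching is **stable** if no family blocks.

Our matchings have the following stronger property.

> **(∗)** Whenever $o\succ_f\mu(f)$, there is a doctor $d\in f$ such that $o(d)$ is a full hospital that ranks every one of its assigned doctors strictly above $d$.

The standard definitions of stability with couples [2, 12, 15] differ when both members apply to the same hospital. Property (∗) implies all of them.

### 1.3 New results

**Theorem 1.** For every market with families of size at most $\ell$, there are nonnegative integer capacities $q'$ with

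$$
|q'_h-q_h|\le \ell-1\quad\text{for all }h\in H,
\qquad
0\le\sum_{h\in H}(q'_h-q_h)\le\ell-1,
$$

under which some matching satisfies (∗), and hence is stable.

For couples, each hospital gains or loses at most one seat, and the market gains at most one seat in total. For $\ell=1$, this is the Gale–Shapley existence theorem.

**Theorem 2.** Let $\ell\ge2$. There are markets with families of size at most $\ell$ as follows.

**(a)** Some market has no stable matching under any capacity vector whose entries all lie in $\{2\ell-2,\dots,4\ell-5\}$, a set of $2\ell-2$ consecutive integers.

**(b)** For every integer $r\ge0$, there is a market in which every $q'$ that admits a stable matching and has $\max_h|q'_h-q_h|\le r$ satisfies $\sum_h(q'_h-q_h)\equiv\ell-1\pmod\ell$.

Thus neither occurrence of $\ell-1$ in Theorem 1 can be reduced. For couples, the need for a nonzero total change was already shown in [20].

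**Corollary 3.** Let $\ell\ge 2$ and let $0\le a\le b$ be integers. Changes in the range $-a\le q'_h-q_h\le b$ suffice for stability in every market with families of size at most $\ell$ if and only if $a+b\ge2\ell-2$.

*Proof.* If $a+b\ge2\ell-2$, apply Theorem 1 to the capacities $q_h+\max(0,\ell-1-a)$. Otherwise, use the market of Theorem 2(a) with $q_h=2\ell-2+a$. ∎

In particular, if hospitals cannot lose seats, then for couples two extra seats per hospital always suffice and are sometimes necessary.

Section 6 shows that finding the outcome of Theorem 1 is in PPAD. Together with a recent hardness result [5], this makes the problem PPAD-complete. Section 7 at least halves the per-capacity bounds of [4] for common quotas and for stable hypergraph matching.

### 1.4 Method

We describe matchings by admission cutoffs, as in [1], and view cutoff vectors as the points of an integer grid. Suppose that at every grid point some hospital has too many or too few doctors. A topological lemma then gives a $k$-dimensional cell of the grid on which $k$ hospitals each have too many doctors at one vertex and too few at another. But the families have at most $k$ alternative choices in total on such a cell. A count shows that this is not enough to move all $k$ loads that far. The total capacity is handled by one extra grid dimension.

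## 2. A lemma on cubes

Let $I$ be a finite ordered set, and let $B=\prod_{i\in I}[0,m_i]$, where the $m_i$ are positive integers. A **cell** of $B$ is a product contained in $B$ in which each factor is $\{a\}$ or $[a,a+1]$ for an integer $a$. A **facet** of a $k$-dimensional cell is a $(k-1)$-dimensional cell contained in it.

Suppose that each integer point $v\in B$ is assigned two disjoint sets $P(v),N(v)\subseteq I$. For a cell $Q$, let $P(Q)$ and $N(Q)$ be the respective unions over the vertices of $Q$.

**Lemma 4.** Assume that for every integer point $v\in B$ and every $i\in I$,

$$
v_i=0\ \Longrightarrow\ i\notin P(v),
\qquad
v_i=m_i\ \Longrightarrow\ i\in P(v).
\tag{1}
$$

Then at least one of the following holds.

1. Some integer point $v$ has $P(v)=N(v)=\varnothing$.
2. For some $k\ge1$, there are a $k$-dimensional cell $Q$, a facet $Q'$ of $Q$, and a set $S\subseteq I$ with $|S|=k$ such that
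$$P(Q')=P(Q)=N(Q)=S.$$

*Proof.* Color each cell $Q$ by the least element of $P(Q)\setminus N(Q)$, or by an extra color $\star$ if this set is empty.

A cell contained in $\{x_i=0\}$ does not have color $i$. A cell $Q$ contained in $\{x_i=m_i\}$ has $i\in P(Q)\setminus N(Q)$, by (1) and disjointness, so it does not have color $\star$.

We first find a chain of cells carrying all the colors. This is the cubical Sperner lemma (cf. [13]) for the barycentric subdivision. We include the argument because Section 6 uses it.

For $x\in B$ and $s\in(0,1]$, define a cell $C_s(x)$ coordinatewise. If $2\operatorname{dist}(x_i,\mathbb Z)<s$, its $i$th factor is the integer nearest to $x_i$. Otherwise its $i$th factor is $[\lfloor x_i\rfloor,\lceil x_i\rceil]$. For fixed $x$, these cells form a chain under inclusion.

Let $\lambda_c(x)$ be the measure of the set of $s$ for which $C_s(x)$ has color $c$. These numbers sum to 1. Changing one coordinate of $x$ by $\delta$ changes $C_s(x)$ only on a set of $s$ of measure at most $2|\delta|$. Hence

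$$g_i=\lambda_i-\lambda_\star\qquad(i\in I)$$

is 4-Lipschitz in each coordinate. Moreover, $g_i\le0$ on $\{x_i=0\}$ and $g_i\ge0$ on $\{x_i=m_i\}$.

The Poincaré–Miranda theorem [14] states that continuous functions on a box with these boundary signs have a common zero. At such a zero, all the $\lambda_c$ are equal and therefore positive. So there is a chain

$$Q_0\subset Q_1\subset\dots\subset Q_{|I|}$$

carrying all $|I|+1$ colors. Necessarily $\dim Q_j=j$.

Let $Q_k$ be the cell of color $\star$, and let $S$ be the set of colors of $Q_0,\dots,Q_{k-1}$. Then $|S|=k$. Every $i\in I\setminus S$ is the color of some $Q_j$ with $j>k$, so $i\notin N(Q_j)\supseteq N(Q_k)$. Since $Q_k$ has color $\star$, we obtain

$$P(Q_k)\subseteq N(Q_k)\subseteq S.$$

If $k=0$, this is the first alternative. If $k\ge1$, we also have $S\subseteq P(Q_{k-1})\subseteq P(Q_k)$, which gives the second. ∎

## 3. Proof of Theorem 1

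### 3.1 Cutoffs

We use two standard devices from the rounding literature [16, 4]: dummy doctors, and priorities refined by the applicant's own preferences.

For each hospital $h$, add $q_h+\ell$ dummy single doctors who apply only to $h$. The hospital ranks them below all real doctors.

A **ticket** at $h$ is a triple $(f,o,d)$, where $o$ is an option on the list of $f$, $d\in f$, and $o(d)=h$. Each ticket belongs to exactly one option of one family. Order the tickets at $h$ by the hospital's ranking of their doctors, best first. Order tickets of the same doctor by the family's ranking of the options, again best first. Let $m_h\ge1$ be the number of tickets at $h$, and put

$$B=\prod_{h\in H}[0,m_h].$$

An integer point $p\in B$ **opens** the first $p_h$ tickets at each hospital $h$. An option is **available** if all its tickets are open. The null option is always available. Let $\mu_p(f)$ be the best available option of $f$.

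Let $L_h(p)$ be the number of doctors, including dummies, that $\mu_p$ sends to $h$.

**Lemma 5.** For every integer point $p\in B$, the restriction of $\mu_p$ to the real doctors is a matching satisfying (∗) under the capacities $q'_h=L_h(p)$.

*Proof.* The capacities are respected by definition. Let $f$ be a real family and let $o\succ_f\mu_p(f)$. Then $o$ is unavailable, so some ticket $(f,o,d)$ at a hospital $h$ is closed. All dummy tickets at $h$ come later and are also closed. Hence $h$ is full with real doctors.

Every doctor assigned to $h$ has an open ticket for her family's chosen option, and this ticket precedes $(f,o,d)$. That doctor cannot be $d$, because $(f,\mu_p(f),d)$ would come after $(f,o,d)$. So she ranks strictly above $d$. ∎

Put $I=\{0,1,\dots,n\}$ and define

$$
F_h(p)=L_h(p)-q_h\quad(h\in H),
\qquad
F_0(p)=-\sum_{h\in H}F_h(p).
$$

Thus $\sum_{h\in I}F_h(p)=0$. Up to an additive constant, $F_0(p)$ is the number of unmatched doctors, including dummies.

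Say that an index $h\in I$ is

- **high** at $p$ if $h\in H$ and $F_h(p)\ge\ell$, or if $h=0$ and $F_0(p)\ge1$;
- **low** at $p$ if $F_h(p)\le-\ell$.

By Lemma 5, Theorem 1 follows once we find a point at which no index is high or low.

If $p_h=0$, hospital $h$ receives nobody. If $p_h=m_h$, it receives all its dummies. So for $h\in H$,

$$
p_h=0\ \Longrightarrow\ F_h(p)\le0,
\qquad
p_h=m_h\ \Longrightarrow\ h\text{ is high at }p.
\tag{2}
$$

### 3.2 How much loads vary on a cell

Maxima and minima over a cell are taken over its vertices.

**Lemma 6.** If $Q$ is a $k$-dimensional cell of $B$ and $v$ is a vertex of $Q$, then

$$
\sum_{h\in I}\Bigl(\max_QF_h-F_h(v)\Bigr)\le\ell k,
\qquad
\sum_{h\in I}\Bigl(F_h(v)-\min_QF_h\Bigr)\le\ell k.
$$

All summands are nonnegative, so these bounds also hold for sums over any subset of $I$.

*Proof.* Exactly $k$ tickets are open at some vertices of $Q$ and closed at others. Call them *contested*.

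Suppose that a family has $j$ contested tickets. At most $j$ of its options contain one. The availability of every other option is constant on $Q$, and among these options only the best available one can ever be chosen. So the family chooses at most $j+1$ different options on $Q$.

Let $A$ be the set of pairs $(f,o)$ such that $f$ chooses $o$ at some vertex of $Q$ and $o\ne\mu_v(f)$. Summing over families gives $|A|\le k$.

For $h\in I$, write $\chi_h(o)=|o^{-1}(h)|$. For every vertex $p$ of $Q$,

$$
F_h(p)-F_h(v)=\sum_{f:\ \mu_p(f)\ne\mu_v(f)}\bigl(\chi_h(\mu_p(f))-\chi_h(\mu_v(f))\bigr).
$$

Consequently,

$$
\max_QF_h-F_h(v)\le\sum_{(f,o)\in A}\chi_h(o),
\qquad
F_h(v)-\min_QF_h\le\sum_{(f,o)\in A}\chi_h(\mu_v(f)).
$$

Sum over $h$, using $\sum_{h\in I}\chi_h(o)\le\ell$ for every option $o$. ∎

### 3.3 Applying the lemma on cubes

There are $n+1$ indices but only $n$ cutoffs. We therefore work in $B\times[0,2]$, where the last coordinate $t$ corresponds to index $0$. Label its integer points $(p,t)$ as follows.

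| Layer | $P(p,t)$ | $N(p,t)$ |
|---|---|---|
| $t=0$ | $\{h\in H:p_h=m_h\}$ | $I\setminus P(p,0)$ |
| $t=1$ | indices high at $p$ | indices low at $p$ |
| $t=2$ | $\{0\}\cup\{h\in H:p_h>0\}$ | $\varnothing$ |

The two sets are always disjoint. Condition (1) follows from the table and (2).

A point with $P=N=\varnothing$ must lie in layer 1, and it is the point we seek. It remains to exclude the second alternative of Lemma 4.

Suppose that a $k$-dimensional cell $R$, with $k\ge1$, and a facet $R'$ satisfy

$$P(R')=P(R)=N(R)=S,\qquad |S|=k.$$

The cell $R$ cannot lie within layer 0 or layer 2, since index $0$ would then belong to exactly one of $P(R)$ and $N(R)$. Three cases remain.

**Case 1: $R=Q\times\{1\}$.** Write $R'=Q'\times\{1\}$. Each index in $S$ is high somewhere on $Q'$ and low somewhere on $Q$. Thus $\max_{Q'}F_h-\min_QF_h$ is at least $2\ell$ for $h\in S\setminus\{0\}$. It is at least $\ell+1$ for $h=0$ if $0\in S$. Therefore

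$$
\sum_{h\in S}\Bigl(\max_{Q'}F_h-\min_QF_h\Bigr)\ge2\ell k-\ell+1.
$$

Choose a vertex $v$ of $Q'$. Apply the first inequality of Lemma 6 to $Q'$ and the second to $Q$. Adding them bounds the same sum by

$$\ell(k-1)+\ell k=2\ell k-\ell,$$

a contradiction.

**Case 2: $R=Q\times[0,1]$.** Points in layer 0 have $P\cup N=I$. Hence $S=I$ and $\dim Q=n$. By (2), $P(p,0)\subseteq P(p,1)$ for every $p$. So every index is high somewhere on $Q$, and

$$\sum_{h\in I}\max_QF_h\ge\ell n+1.$$

But $\sum_{h\in I}F_h(v)=0$ at any vertex $v$, so Lemma 6 bounds this sum by $\ell n$, a contradiction.

**Case 3: $R=Q\times[1,2]$.** Here $\dim Q=k-1$ and $0\in S$. Fix a vertex $v$ of $Q$. Every $h\in I\setminus S$ lies outside $P(v,2)$, so $v_h=0$, and $F_h(v)\le0$ by (2). It follows that $\sum_{h\in S}F_h(v)\ge0$.

Since $N$ is empty in layer 2, every index in $S$ is low somewhere on $Q$. Hence

$$\sum_{h\in S}\Bigl(F_h(v)-\min_QF_h\Bigr)\ge\ell k.$$

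Lemma 6 bounds this sum by $\ell(k-1)$, a contradiction.

This proves Theorem 1. ∎

## 4. The bound per hospital is optimal

We prove Theorem 2(a). Fix $\ell\ge2$ and put $W=2\ell-2$.

A **design** consists of hospitals and families of size at most $\ell$. Each family has a first option and a second option, which use disjoint sets of hospitals. The second option may be null. The first option sends a designated member to some hospital as a **junior** applicant, and sends no other member to that hospital. All other applications in either option are **senior**.

A design is **complete** if every hospital has exactly one junior applicant and exactly $W$ senior applicants.

A **selection** chooses the first or the second option of every family. Under a selection, a hospital is **crowded** if it receives all its applicants, and **deserted** if it receives none.

To turn a complete design into a market, add for each hospital $W-1$ singles who apply only to it. Each hospital ranks its seniors first, then its singles, and its junior last.

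**Lemma 7.** Suppose that every selection in a complete design has a crowded or a deserted hospital. Then its market has no stable matching for any $q'\in\{W,\dots,2W-1\}^H$.

*Proof.* Suppose that a stable matching exists. Since $q'_h\ge W$, a senior applicant is always among the $q'_h$ best applicants of $h$. So every family of the design gets its first or second option, as otherwise it would block with the second. The matching therefore defines a selection.

Suppose that $h$ is crowded. It holds its junior, so it must hold all its singles, or one of them would block. Its load is then $W+(W-1)+1=2W>q'_h$, which is impossible.

Suppose that $h$ is deserted. Its load is at most $W-1$, so it has a free seat. The family of its junior does not have its first option. That option sends only the junior to $h$, and its other applications are senior. So the family blocks. ∎

### 4.1 A small example for couples

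There are four hospitals and four couples. There are also four singles $s_1,\dots,s_4$, where $s_h$ applies only to $h$.

| Couple | Acceptable pairs | Hospital | Ranking |
|---|---|---|---|
| $(a,a')$ | $(1,2)$ | 1 | $c\succ d'\succ s_1\succ a$ |
| $(b,b')$ | $(3,4)$ | 2 | $a'\succ d\succ s_2\succ c$ |
| $(c,c')$ | $(2,4)\succ(1,3)$ | 3 | $c'\succ d'\succ s_3\succ b$ |
| $(d,d')$ | $(4,1)\succ(2,3)$ | 4 | $b'\succ c'\succ s_4\succ d$ |

This is the market of a complete design with $W=2$.

In any selection, the pairs chosen by $(c,c')$ and $(d,d')$ share exactly one hospital $x$ and both miss exactly one hospital $y$. Checking the four possibilities shows that $\{x,y\}$ is $\{1,2\}$ or $\{3,4\}$. So one of the first two couples applies to exactly $x$ and $y$. If that couple is matched, $x$ is crowded. Otherwise $y$ is deserted.

By Lemma 7, no capacity vector in $\{2,3\}^4$ admits a stable matching. With $q=(2,2,2,2)$, this answers Question 2 in the negative.

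No acceptable pair repeats a hospital, so the definitions of stability in [2, 12, 15] all agree on this example.

### 4.2 Every family size

We build a design recursively, in the spirit of the tree constructions of unsatisfiable formulas in [10].

A **gadget** is a design with the following properties.

- One hospital, the **root**, has no junior applicant. Every other hospital has exactly one.
- Every hospital has at most $W$ senior applicants.
- Every selection has both a crowded hospital and a deserted hospital, possibly the same one.

The **deficit** of a hospital is $W$ minus its number of senior applicants. A gadget has **type** $(a,b)$ if its root has deficit $a$ and its other hospitals have total deficit $b$. A single hospital with no applicants is a gadget $T$ of type $(W,0)$.

Let $X$ be a gadget of type $(a,b)$, and let $Y$ be a gadget with total deficit at least $\ell$. Form $X\circ Y$ from disjoint copies of $X$ and $Y$ and one new family of size $\ell$.

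- The first option sends a junior to the root of $X$, and sends $\min(b,\ell-1)$ seniors to other hospitals of $X$. Any remaining members are unmatched.
- The second option sends $\ell$ seniors to hospitals of $Y$, as many as possible to its root.

In both options, no hospital gets more new seniors than its deficit. The root of $X\circ Y$ is the root of $Y$.

The result is again a gadget. If the new family takes its first option, a crowded hospital of $X$ stays crowded and a deserted hospital of $Y$ stays deserted. If it takes its second option, the roles of $X$ and $Y$ are exchanged.

We now compute types. The gadget $T\circ T$ has type $(\ell-2,2\ell-2)$. If $X$ has type $(\ell-2,b)$ with $b\ge\ell-1$, then $X\circ T$ has type

$$\bigl(\ell-2,\ (\ell-2)+b-(\ell-1)\bigr)=(\ell-2,\ b-1).$$

Applying this operation $\ell-2$ times to $T\circ T$ gives a gadget $U$ of type $(\ell-2,\ell)$.

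If $X$ has type $(a,b)$ with $b\ge\ell-1$, then $X\circ U$ has type

$$\bigl(0,\ a+b-(\ell-1)+(\ell-2)\bigr)=(0,\ a+b-1).$$

So $U\circ U$ has type $(0,2\ell-3)$. Applying $X\mapsto X\circ U$ another $\ell-2$ times gives a gadget of type $(0,\ell-1)$.

Add one last family. Its first option supplies the root's junior and the $\ell-1$ missing seniors. Its second option is null. The design is now complete.

If the last family takes its first option, a crowded hospital of the gadget stays crowded. Otherwise a deserted hospital stays deserted. Lemma 7 now proves Theorem 2(a). ∎

## 5. The bound on the total is optimal

We prove Theorem 2(b). Index the hospitals by $\mathbb Z_{\ell+1}$, and give each the capacity $M=3r\ell+1$. The total capacity is congruent to $1$ modulo $\ell$.

For each $i\in\mathbb Z_{\ell+1}$, create $M+r+1$ families of *class* $i$. Each has $\ell$ members and one non-null option, which sends one member to every hospital except $i$. Hospital $h$ ranks the classes from worst to best as

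$$h+1,\ h+2,\ \dots,\ h+\ell,$$

and ranks doctors within a class arbitrarily.

Consider a stable matching under capacities $q'_h\in[M-r,M+r]$. Let $x_i$ be the number of matched families of class $i$, and put $X=\sum_i x_i$. The load of hospital $h$ is $X-x_h$.

For each $i$, some family of class $i+1$ is unmatched. Since it does not block, some hospital $h\ne i+1$ is full and ranks all its doctors above that family's applicant. In particular, $X\ge M-r$.

Every hospital other than $i$ and $i+1$ ranks class $i$ below class $i+1$. So if $x_i>0$, the hospital just found must be $h=i$. Thus

$$x_i>0\quad\Longrightarrow\quad\text{hospital }i\text{ is full}.$$

Suppose that $x_j=0$ for some $j$. Then hospital $j$ has load $X$, so $X\le M+r$. Every positive $x_i$ equals $X-q'_i$ and is therefore at most $2r$. This gives $X\le2r\ell<M-r$, a contradiction.

So every hospital is full, and $\sum_hq'_h=\ell X$. The total change is therefore congruent to $-1$ modulo $\ell$. ∎

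## 6. Computational complexity

Assume that all preference lists are given explicitly.

**Theorem 8.** For every fixed $\ell\ge2$, finding capacities and a stable matching as in Theorem 1 is PPAD-complete.

*Proof.* Csáji [5, Section 5] proved that for markets with couples and every fixed $r\ge1$, it is PPAD-hard to find capacities with $\max_h|q'_h-q_h|\le r$ together with a stable matching. Taking $r=\ell-1$ gives hardness. We prove membership.

First, the color of a cell of $B\times[0,2]$ can be computed in polynomial time. It suffices to compute $\max_QF_h$ and $\min_QF_h$ for a cell $Q$ of $B$. Let $u$ and $w$ be its least and greatest vertices.

The options that $f$ chooses somewhere on $Q$ are exactly those that are available at $w$ and weakly preferred to $\mu_u(f)$. These conditions are necessary because availability is monotone in the cutoffs. They are sufficient because we can start at $u$ and open only that option's contested tickets.

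Different families depend on disjoint sets of free coordinates of $Q$. So the maximum and minimum of $F_h$ can be computed family by family. The dummies need not be listed, since their contribution can be read from the cutoffs.

Now take the functions $g_i$ from the proof of Lemma 4, for the labeling in Section 3.3. Let $G(x)$ be the coordinatewise projection of $x-g(x)$ onto $B\times[0,2]$. This self-map of the box is computable in polynomial time and has a polynomial Lipschitz constant. For such maps, finding a rational $x$ with $\|G(x)-x\|_\infty\le\varepsilon$ is in PPAD [17, 8]. Take $\varepsilon=1/(9(n+2))$.

Such a point satisfies $|g_i(x)|\le4\varepsilon$ for every $i$. This is immediate if the projection does not affect coordinate $i$. If it raises that coordinate to 0, then $x_i\le\varepsilon$ and $g_i(x)>0$. The boundary sign and the Lipschitz bound then give $g_i(x)\le4\varepsilon$. The upper boundary is symmetric.

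The $n+2$ numbers $\lambda_c(x)$ thus sum to 1 and differ pairwise by at most $8\varepsilon<1/(n+2)$. So all are positive, and the chain $C_s(x)$ carries every color. By the proof of Lemma 4 and Section 3.3, its smallest cell is a point $(p,1)$ with no high or low index. Lemma 5 turns $p$ into the required solution. ∎

## 7. Two further consequences

### 7.1 Common quotas

In college admission with common quotas, quotas are imposed on possibly overlapping sets of colleges. Each set ranks its applicants, and a college's own quota is treated as a one-element set. A feasible assignment is stable if, whenever a student prefers a college to her assignment, some set containing that college is full and holds no student ranked below her.

When each college belongs to at most $\ell$ sets, Csáji [4] proved that changing each quota by at most $2\ell-1$ suffices for stability.

**Corollary 9.** Changing each quota by at most $\ell-1$ suffices.

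*Proof.* Treat each set as a hospital and each student as a family of $\ell$ copies of herself. Hospitals rank the copies as they rank the students, breaking ties between copies arbitrarily. Each acceptable college becomes an option that sends one copy to each set containing that college. Apply Theorem 1. Property (∗) implies the stated stability condition. ∎

### 7.2 Hypergraph matching

In stable hypergraph matching, each vertex has a capacity and strictly ranks its incident edges. A set of edges respecting the capacities is stable if every unchosen edge contains a full vertex that prefers all its chosen edges to it.

For edges of size at most $\ell$, Csáji [4] proved that changing each capacity by at most $\ell-1$ suffices, with total change between $0$ and $\ell-1$. Without a condition on the total, the individual bound can be halved.

**Theorem 10.** For $\ell\ge3$, changing each capacity by at most $\lfloor(\ell-1)/2\rfloor$ suffices. In particular, a change of one suffices for edges of size at most four.

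We use the following theorem of Thomassen [19]; see also [11]. *If all row and column sums of a square 0–1 matrix equal $\ell\ge4$, then its columns can be colored with two colors so that every row has a 1 in a column of each color.*

*Proof.* Treat vertices as hospitals. Treat each edge as a family with one non-null option, which sends one member to each of its vertices. Construct $B$ and $F_h$ as in Section 3.1, regarding the dummies as one-element edges.

Put $r=\lfloor(\ell-1)/2\rfloor$. Apply Lemma 4 to $B$, with index set $H$ and

$$P(p)=\{h\in H:F_h(p)>r\},\qquad N(p)=\{h\in H:F_h(p)<-r\}.$$

Condition (1) follows from (2). By Lemma 5, it suffices to find a point where both sets are empty. So we may assume that there is a $k$-dimensional cell $Q$ with $P(Q)=N(Q)=S$ and $|S|=k\ge1$.

Let $E'$ be the set of edges chosen at some but not all vertices of $Q$. Each has a contested ticket, so $|E'|\le k$. The load of each $h\in S$ varies by at least $2r+2$ on $Q$, so $h$ lies in at least $2r+2$ edges of $E'$. Hence

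$$(2r+2)k\le\ell|E'|\le\ell k.$$

For odd $\ell$, this is impossible. For even $\ell$, equality holds throughout. Then $|E'|=k$, each edge of $E'$ has $\ell$ vertices in $S$, and each $h\in S$ lies in exactly $\ell$ edges of $E'$.

Each edge of $E'$ has exactly one contested ticket. So for every subset of $E'$, some vertex of $Q$ chooses exactly that subset from $E'$. For $h\in S$, the function $F_h$ reaches both a value at most $-\ell/2$ and a value at least $\ell/2$ on $Q$. It must therefore equal $-\ell/2$ plus the number of chosen edges of $E'$ containing $h$.

Apply Thomassen's theorem to the incidence matrix of $S$ and $E'$. Take the vertex $p$ of $Q$ that chooses exactly one color class. Each $h\in S$ then lies in between $1$ and $\ell-1$ chosen edges of $E'$, so $|F_h(p)|\le\ell/2-1=r$. Since $P(p),N(p)\subseteq S$, both sets are empty. ∎
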